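\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{algo}[thm]{Algorithm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\smin}{\sigma_{\min}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title{A quantitative Brakke inequality for the thresholding scheme\\ with arbitrary metric surface tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the interfaces computed by the multi-phase thresholding scheme, with explicit weights, satisfy Brakke's inequality up to an error which is a power of the time-step size. The estimate holds through all singularities, and its constant depends neither on the number of phases nor on the surface tensions. We do not assume that the energies converge. The surface tensions only have to satisfy the triangle inequality, so the scheme need not have the usual minimizing movements structure. In the limit we obtain a rectifiable Brakke flow with quantized density which transports the phases.
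\end{abstract}

\section{Introduction}

The scheme of Merriman, Bence and Osher \cite{MBO} moves a partition by alternating a convolution with a pointwise selection of the best phase. Esedo\u{g}lu and Otto \cite{EO} extended it to general surface tensions $\sigma_{ij}$. They showed that it is a minimizing movements scheme when the matrix $\sigma$ is conditionally negative definite.

For two phases, the comparison principle gives convergence to the level set flow \cite{BG,Ev}. For more phases, Laux and Otto proved convergence to a distributional solution \cite{LO16}. In \cite{LO}, the starting point of this paper, they proved convergence to a $BV$ version of Brakke's flow \cite{Br}. See \cite{LL} for general mobilities. These results use the conditional negativity of $\sigma$ and give no rate. They also assume that no energy is lost in the limit:
\begin{equation}\label{conv}
\int_0^T E_h(\chi^h)\,dt\to\int_0^T E(\chi)\,dt.
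\end{equation}
Fuchs and Laux \cite{FL} verified \eqref{conv} for two phases and mean convex data.

Unconditional convergence to Brakke flows is known for other approximations. These include the scalar Allen--Cahn equation \cite{Il93,To} and the multi-phase construction of Kim, Stuvard and Tonegawa \cite{KT,ST}. Very recently, Laux and Takasao \cite{LT} treated a weakly coupled Allen--Cahn system, and De Gennaro and Stuvard \cite{DS} treated the two-phase Almgren--Taylor--Wang scheme in dimensions up to seven.

\medskip

We strengthen the theorem of \cite{LO} in three ways. First, we prove Brakke's inequality at positive time-step size $h$, with an algebraic error and without \eqref{conv}. Second, we allow all surface tensions which satisfy the triangle inequality. Third, the estimate is uniform. The number of phases, the tensions and the initial data enter the relative error only through one number, which measures the volume of the $\sqrt h$-neighborhood of the interfaces.

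The results are stated in Section~\ref{s2}. Section~\ref{s3} describes the ingredients and their origins, and Section~\ref{s4} contains the proofs.

\medskip

We work on the torus $\T=\R^d/\Lambda\mathbb Z^d$ with $d\ge2$. A partition is a measurable map $u\colon\T\to\{1,\dots,P\}$, which we identify with the vector $\chi$ of the functions $\chi_i=\mathbf 1_{\{u=i\}}$. Our only assumption on $\sigma_{ij}=\sigma(i,j)$ is that it is a metric:
\begin{equation}\label{metric}
\sigma_{ii}=0,\qquad \sigma_{ij}=\sigma_{ji}>0\quad(i\ne j),\qquad \sigma_{ij}\le\sigma_{ik}+\sigma_{kj}.
\end{equation}
We put $\smin=\min_{i\neq j}\sigma_{ij}$. Condition \eqref{metric} does not imply conditional negativity. For example, split five phases into groups of two and three, with tension $1.9$ within a group and $1$ across. The quadratic form is then positive at $(3,3,-2,-2,-2)$.

Let $G$ be the standard Gaussian on $\R^d$, let $\eps=\sqrt{2h}\le1$, and let $G_h=\eps^{-d}G(\cdot/\eps)$.

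\begin{algo}\label{algo}
The partition $u^{n+1}$ is obtained from $u^n$ as follows.
\begin{enumerate}
\item Compute $\phi_i^n:=G_h*\sigma(i,u^n)$ for $i=1,\dots,P$.
\item Let $u^{n+1}(x)$ be the smallest index $i$ which minimizes $\phi^n_i(x)$.
\end{enumerate}
\end{algo}

A superscript $h$ denotes the piecewise constant interpolation, as in $\chi^h(t)=\chi^{\lfloor t/h\rfloor}$. With $c_*=\int|z_1|G\,dz$ we set
\[
E_h(\chi)=\frac1{c_*\eps}\int\chi\cdot\sigma\,G_h*\chi\,dx,\qquad
\mu_\chi=\sum_{i<j}\sigma_{ij}\,\Hd\llcorner\Sigma_{ij},\qquad E(\chi)=\mu_\chi(\T).
\]
Here $\Sigma_{ij}$ is the common reduced boundary of Phases $i$ and $j$. One has $E_h\le E$, see \cite{EO}. Our time and energy differ from those of \cite{LO} by constant factors, so that the limiting law is $V=H$. The constant in $\lesssim$ depends only on $d$ and on the parameters shown as subscripts.

\section{Brakke's inequality and main results}\label{s2}

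\begin{defn}\label{defB}
A family $(\mu_t)_{t\ge0}$ of finite measures on $\T$ is a \emph{rectifiable Brakke flow} if the following holds. For a.e.\ $t$, the measure $\mu_t$ is $(d-1)$-rectifiable, with unit normal $\nu$. There is a normal vector field $H\in L^2(d\mu_t\,dt)$ with
\begin{equation}\label{defH}
\iint(\Id-\nu\otimes\nu):\nabla B\,d\mu_t\,dt=-\iint H\cdot B\,d\mu_t\,dt
\end{equation}
for all test vector fields $B$. Finally, for all smooth $\zeta\ge0$ and all $0\le t_1\le t_2$,
\begin{equation}\label{brakke}
\int\zeta\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\zeta+H\cdot\nabla\zeta-\zeta|H|^2\big)\,d\mu_t\,dt .
\end{equation}
\end{defn}

As in \cite{DS}, we use a dual form of \eqref{brakke} in which $H$ does not appear. Let
\[
\mathcal B(\zeta,B):=\partial_t\zeta+(\Id-\nu\otimes\nu):\nabla(2\zeta B-\nabla\zeta)+\zeta\,(B\cdot\nu)^2 .
\]
A family of rectifiable measures is a Brakke flow if and only if
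\begin{equation}\label{dual}
\int\zeta\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\mathcal B(\zeta,B)\,d\mu_t\,dt
\end{equation}
for all smooth $\zeta\geq0$ and $B$ and all $t_1\le t_2$. Indeed, \eqref{dual} with $\zeta=1$ bounds the left-hand side of \eqref{defH} by a multiple of $\|B\cdot\nu\|_{L^2}$, and this yields a normal field $H$. The right-hand side of \eqref{dual} then exceeds that of \eqref{brakke} by $\iint\zeta|H-(B\cdot\nu)\nu|^2$, whose infimum over $B$ is zero.

\medskip

The functions $\phi^n_i$ are analytic, so $u^{n+1}$ is a partition of finite perimeter. Denote its interfaces by $\Sigma_{ij}^{n+1}$ and their normal by $\nu$. We define an energy density and a weighted area by
\begin{equation}\label{defe}
e^n:=\frac1{c_*\eps}\min_i\phi_i^n,\qquad
\mu^n:=\sum_{i<j}\theta^n_{ij}\,\Hd\llcorner\Sigma_{ij}^{n+1},\qquad
\theta^n_{ij}:=\frac{\eps}{c_*}\,|\nabla(\phi_i^n-\phi_j^n)| .
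\end{equation}
Since $|\sigma(i,\cdot)-\sigma(j,\cdot)|\le\sigma_{ij}$, we have $\theta_{ij}^n\le\sigma_{ij}$. Equality holds for an isolated flat interface. The small parameter in our estimate is
\[
\delta:=\sqrt h\,\Big(1+\frac{E_0}{\smin}\Big),\qquad\text{where } E_0:=E_h(\chi^0).
\]

\begin{thm}[Quantitative Brakke inequality]\label{T1}
Let $0<\gamma<\frac1{2d}$ and $T<\infty$, and let $\zeta\ge0$ and $B$ be smooth on $\T\times[0,T]$. There is a constant $C=C(d,\Lambda,\gamma,T,\zeta,B)$ with the following property. For every $h\le\frac12$, every $P$, every metric $\sigma$, every measurable partition $\chi^0$ and all $0\le t_1\le t_2\le T$,
\begin{equation}\label{main1}
\Big|\int_{t_1}^{t_2}\Big(\int\zeta\,e^h\,dx-\int\zeta\,d\mu^h_t\Big)dt\Big|\le CE_0\,\delta^\gamma
\end{equation}
and
\begin{equation}\label{main2}
\int\zeta\,e^h\,dx\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\mathcal B(\zeta,B)\,d\mu_t^h\,dt+CE_0\,\delta^\gamma .
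\end{equation}
\end{thm}

\begin{rem}
For fixed $\sigma$ and a fixed datum of finite energy, the error is $O(h^\alpha)$ for every $\alpha<\frac1{4d}$. We do not expect this exponent to be optimal.

The theorem also applies when $P$, $\sigma$ and $\chi^0$ depend on $h$. The relative error vanishes as soon as $E_0/\smin=o(h^{-1/2})$, and for \eqref{main1} this range is optimal. To see this, take two phases in stripes of width $L\eps$ normal to the first axis. They are stationary by symmetry, and $\delta$ is of order $1/L$ for small $h$. In the notation of Section~\ref{s3} with $\omega=1$, the function $F$ is bounded and depends only on $z_1$. Hence \eqref{Mid} and \eqref{linear} give $\int e^n\,dx-\mu^n(\T)=\int S^n_{11}\,dx\ge c(L)E_0$ with $c(L)>0$.
\end{rem}

For fixed surface tensions we can describe the limit precisely.

\begin{thm}[The limit]\label{T2}
Let $\sigma$ be a metric and let $E(\chi^0)<\infty$. Every sequence $h\downarrow0$ has a subsequence along which $\chi^h(t)\to\chi(t)$ in $L^1$ and $e^h(t)\,dx\rightharpoonup\mu_t$ for all $t\ge0$. Moreover:
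\begin{enumerate}
\item[(i)] $(\mu_t)$ is a rectifiable Brakke flow with $\mu_0=\mu_{\chi^0}$, and $\mu_t\ge\mu_{\chi(t)}$ for all $t$. After integration in time, the varifolds of $\mu^h_t$ converge to those of $\mu_t$.
\item[(ii)] For a.e.\ $t$, the density of $\mu_t$ is $\mu_t$-a.e.\ a finite sum of surface tensions $\sigma_{ij}$.
\item[(iii)] $\chi\in C^{1/2}([0,\infty);L^1)$, $\chi(0)=\chi^0$, and $\partial_t\chi_i+H\cdot\nabla\chi_i=0$ in the sense of distributions.
\end{enumerate}
\end{thm}

By \eqref{defe} we have $\int e^n\,dx\le E_h(\chi^n)$. So if \eqref{conv} holds, (i) forces $\mu_t=\mu_{\chi(t)}$ for a.e.\ $t<T$. This recovers the theorem of \cite{LO}, and by (iii) that of \cite{LO16}, now for every metric $\sigma$. Without \eqref{conv} we do not claim that $\mu_t=\mu_{\chi(t)}$.

The triangle inequality is necessary for Theorem~\ref{T2}. Suppose that $\sigma_{13}>\sigma_{12}+\sigma_{23}$ and that $\chi^0$ is a slab of Phase 1 in Phase 3. Then $\phi_2^0$ lies below $\min\{\phi_1^0,\phi_3^0\}$ by a fixed amount in a layer of width comparable to $\eps$. Therefore $\mu_0(\T)<E(\chi^0)$.

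\section{The two-step energy and idea of proof}\label{s3}

The density $e^n$ couples two consecutive partitions. We write
\[
f^n(x,z):=\frac{\sigma\big(u^{n+1}(x),u^n(x+\eps z)\big)}{c_*\eps},\qquad\text{so that}\qquad e^n=\int Gf^n\,dz .
\]
Its integral decreases without any sign condition on the matrix $\sigma$. Lyapunov functionals of this type are classical for threshold automata \cite{GO,PS}. We also need the second moments
\[
M^n:=\int(z\otimes z-\Id)\,Gf^n\,dz,\qquad S^n:=e^n\,\Id-M^n,\qquad \xi^n:=e^n-\tr M^n .
\]
Here $S^n$ is the stress tensor, and $\xi^n$ plays the role of Ilmanen's discrepancy \cite{Il93}. The dissipation density $D^n\ge0$ is defined by
\[
e^{n+1}(y)+hD^n(y)=\frac1{c_*\eps}\,\phi^{n+1}_{u^n(y)}(y).
\]

The first lemma takes the place of De Giorgi's interpolation in \cite{LO}. It comes from comparing $u^{n+2}$ with $u^n$ transported along $B$ for the time $2h$. Transported competitors serve the same purpose in \cite{DS}.

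\begin{lem}[Local energy balance]\label{Lbal}
For all $N$,
\begin{equation}\label{apriori}
\int e^N dx+h\sum_{n<N}\int D^n dx=\int e^0dx\le E_0 .
\end{equation}
If $\zeta\ge0$ and $B$ are smooth and $\eps\|B\|_\infty+\eps^2\|\nabla B\|_\infty\le\frac12$, then
\begin{gather}
\Big|\int\zeta\Big(\frac{e^{n+1}-e^n}h+D^n\Big)+S^n:\nabla^2\zeta\,dx\Big|\le C\eps E_0,\label{balance}\\
\begin{split}
-\int\zeta D^n dx\le{}&\int 2S^n:\nabla(\zeta B)+\zeta\,B\cdot M^nB\,dx+C_d\,\eps\|\nabla^2B\|_\infty\int\zeta e^ndx\\
&+C\eps\big(1+\|\nabla B\|_\infty+\eps\|\nabla^2B\|_\infty\big)E_0 .
\end{split}\label{diss}
\end{gather}
Here $C_d$ depends only on $d$, and $C$ only on $d$ and on bounds for $\|\zeta\|_{C^3}$ and $\|B\|_\infty$.
\end{lem}

The tensor $M^n$ is tied to the discrete interfaces by an exact identity.

\begin{lem}\label{LM}
In the sense of distributions,
\begin{equation}\label{Mid}
M^n=\nu\otimes\nu\,\mu^n+\eps^2\nabla^2e^n .
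\end{equation}
\end{lem}

Thus Theorem~\ref{T1} reduces to a bound on the scalar $\xi^n$. We omit the index $n$ when it is fixed. The triangle inequality enters through subadditivity in $z$, as in the monotonicity lemma of \cite{EO}. Since $f$ compares two different partitions, only chains with an odd number of links are available.

\begin{lem}[Odd subadditivity]\label{Lsub}
Let $\kappa\in[0,1]$, and let the weight $\omega\geq0$ satisfy $\omega(x+\eps w)\le\exp(\kappa|w|)\,\omega(x)$ for all $x,w$. Put
\[
F(z):=\frac12\int\omega(x)\big(f(x,z)+f(x,-z)\big)dx,\qquad m:=\int\omega e\,dx .
\]
Then $F$ is continuous, and for odd $N$
\begin{equation}\label{sub}
F(z_1+\dots+z_N)\le\exp\big(\kappa\max_k|z_1+\dots+z_k|\big)\sum_kF(z_k).
\end{equation}
Moreover $F(z)\lesssim(1+|z|)\exp(\kappa|z|)\,m$. For every Lipschitz function $\zeta\ge0$,
\begin{equation}\label{moment}
\int\zeta f(x,z)\,dx\lesssim\exp(2|z|)\int\big(\zeta+\eps\|\nabla\zeta\|_\infty\big)e\,dx .
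\end{equation}
\end{lem}

The next proposition is the central one. It says that the averaged stress is almost nonnegative, and that its smallest eigenvalue controls the discrepancy. Call a smooth even function $\tilde p$ \emph{admissible} if $\int_0^\infty s\tilde p\,ds=0$ and $\tilde p(s)\exp(s^2/2)$ is bounded.

\begin{prop}[Stress and discrepancy]\label{Prig}
There is $C_0=C_0(d)$ such that, in the setting of Lemma~\ref{Lsub} and for every unit vector $\nu$,
\[
\tau:=\int\omega\,\nu\cdot S\nu\,dx+C_0\kappa m\ge0 .
\]
Write $z=s\nu+z'$ with $z'\perp\nu$. For every $\beta\in(0,1)$ and every admissible $\tilde p$,
\begin{align}
\Big|\int\omega\,\xi\,dx\Big|&\lesssim_\beta\tau^\beta m^{1-\beta},\label{discr}\\
\Big|\int\tilde p(s)\exp(-|z'|^2/2)\,F(z)\,dz\Big|&\lesssim_{\tilde p}\tau .\label{linear}
\end{align}
\end{prop}

Let $\rho$ be the probability density on $\R^d$ proportional to $\exp(-\sqrt{1+|x|^2})$. A subscript $\ell$ denotes convolution with $\rho_\ell=\ell^{-d}\rho(\cdot/\ell)$. For $\ell\ge\eps$, the periodized translates of $\rho_\ell$ are weights as in Lemma~\ref{Lsub}, with $\kappa=\eps/\ell$. So if $\lambda_1\le\lambda_2\le\dots$ are the eigenvalues of $S_\ell$, we have pointwise
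\begin{equation}\label{pointwise}
\lambda_1+C_0\kappa e_\ell\ge0,\qquad |\xi_\ell|\lesssim_\beta(\lambda_1+C_0\kappa e_\ell)^\beta e_\ell^{1-\beta}.
\end{equation}
The eigenvalue $\lambda_1$ will be small because the energy lives on a set of small volume.

\begin{lem}[Concentration]\label{Lconc}
For $n\ge1$, let $I$ be the set of points $x$ such that $u^n$ and $u^{n+1}$ are not one and the same constant on $B_\eps(x)$. Then $e^{n-1}+e^n\gtrsim\smin/\eps$ on $B_\eps(x)$ for every $x\in I$. If $\ell\ge\eps$, $R\ge1$ and $\dist(x,I)\ge2R\ell$, then $e^n_\ell(x)\lesssim\exp(-R/2)\,e^n_{2\ell}(x)$.
\end{lem}

A matrix field with controlled divergence must degenerate where it concentrates. The qualitative form of this principle is due to De Philippis and Rindler \cite{DR}. Serre \cite{Se} quantified it for nonnegative fields by testing with Brenier maps. De Philippis and Pigati \cite{DP} proved a planar inequality which tolerates a negative part. Our stress is only almost nonnegative, so we need a test function with bounded Hessian. We obtain it as the Moreau envelope of a suitable Brenier potential.

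\begin{lem}[A convex test function]\label{Lconv}
Let $A\subset\R^k$ be compact. There is $\psi\in C^{1,1}(\R^k)$ with
\[
0\le\nabla^2\psi\le\Id,\qquad|\nabla\psi|\lesssim_k|A|^{1/k},\qquad\Delta\psi\ge\tfrac12\ \text{ a.e.\ on }A .
\]
\end{lem}

Testing \eqref{diss} with a multiple of $\nabla\psi$ gives the rate.

\begin{prop}[Decay of the discrepancy]\label{Pdecay}
Let $\gamma<\frac1{2d}$, $\kappa=\delta^{1/(2d)}$ and $\ell=\eps/\kappa$. If $\delta$ is small in terms of $d$ and $\Lambda$, then
\[
\int_0^T\!\!\int|\xi^h_\ell|\,dx\,dt\lesssim_{\Lambda,\gamma,T}E_0\,\delta^\gamma .
\]
\end{prop}

For Theorem~\ref{T2} we also need a lower density bound. It follows from Lemma~\ref{Lconv} with $k=d-1$, applied to the projections of the interfaces; compare the projection method in \cite{DP}. The quantization then rests on Allard's strong constancy lemma.

\begin{prop}[Structure of a time slice]\label{Pslice}
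Fix $\sigma$, and consider a sequence $h\to0$ with $E_0$ bounded and with indices $n=n(h)\ge1$. Suppose that $e^n\,dx\rightharpoonup\mu$, that $\xi^n\,dx\rightharpoonup0$, and that $\int(D^{n-1}+D^n)\,dx$ is bounded. Then $\mu$ is rectifiable, and its density is $\mu$-a.e.\ a finite sum of surface tensions. The varifolds of $\mu^n$ converge to the varifold of $\mu$.
\end{prop}

\section{Proofs}\label{s4}

We deduce the two theorems first and then prove the statements of Section~\ref{s3}. We will use twice that an absolute majority always wins:
\begin{equation}\label{major}
G_h*\chi^n_i(x)>\tfrac12\quad\Longrightarrow\quad u^{n+1}(x)=i .
\end{equation}
Indeed, \eqref{metric} gives $\phi_j^n-\phi_i^n\ge\sigma_{ij}(2G_h*\chi_i^n-1)$.

\begin{proof}[Proof of Theorem~\ref{T1}]
By \eqref{apriori}, \eqref{moment} and \eqref{Mid}, the masses of $e^n$, $M^n$ and $\mu^n$ are $\lesssim E_0$. We may therefore assume that $\delta$ is small.

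Let $\ell$ be as in Proposition~\ref{Pdecay}, and note that $\ell\lesssim\delta^\gamma$. For smooth $\varphi$,
\[
\Big|\int\varphi\,\xi^n dx\Big|\lesssim\|\varphi\|_\infty\int|\xi^n_\ell|\,dx+\ell\,\|\nabla\varphi\|_\infty E_0 .
\]
After integration in time, the right-hand side is $O(E_0\delta^\gamma)$. By \eqref{Mid},
\[
e^n=\mu^n+\xi^n+\eps^2\Delta e^n,\qquad
S^n=(\Id-\nu\otimes\nu)\mu^n+\xi^n\Id+\eps^2(\Delta e^n\,\Id-\nabla^2e^n).
\]
So in space-time integrals against smooth functions we may replace $e^h$, $M^h$ and $S^h$ by $\mu^h$, $\nu\otimes\nu\,\mu^h$ and $(\Id-\nu\otimes\nu)\mu^h$, at the cost $O(E_0\delta^\gamma)$. This proves \eqref{main1}.

Now apply \eqref{balance} and \eqref{diss} with $\zeta$ and $B$ frozen at time $nh$, and sum over $n$. We obtain
\[
\int\zeta e^hdx\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\partial_t\zeta\,e^h+S^h:\nabla(2\zeta B-\nabla\zeta)+\zeta B\cdot M^hB\,dx\,dt+C\eps E_0 .
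\]
The same replacement gives \eqref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
\step{Step 1: Compactness.}
By \eqref{balance}, the sequence $n\mapsto\int\zeta e^ndx-C_\zeta nh$ is nonincreasing for each smooth $\zeta\ge0$. Helly's theorem gives a subsequence with $e^h(t)\,dx\rightharpoonup\mu_t$ for all $t$.

We have $\sigma(u^n(x),u^n(x+\eps z))\le c_*\eps(f^n(x,0)+f^n(x,z))$. Lemma~\ref{Lsub} with $\omega=1$ therefore yields
\begin{equation}\label{space}
\|\chi^n(\cdot+y)-\chi^n\|_{L^1}\lesssim_\sigma(\eps+|y|)E_0 .
\end{equation}

For the time variable we compare with the two-phase scheme and argue as in \cite{LO16}. Let $w^0=\chi_i^n$ and $w^{k+1}=\mathbf 1_{\{G_h*w^k>1/2\}}$. By \eqref{major} and induction, $w^k\le\chi_i^{n+k}$. Put $J(w)=\int(1-w)\,G_h*w\,dx$. Expanding this quadratic functional and using Plancherel's identity, we find
\[
\|G_{h/2}*(w^{k+1}-w^k)\|_{L^2}^2\le J(w^k)-J(w^{k+1}),\qquad\|w^k-G_{h/2}*w^k\|_{L^2}^2\le J(w^k).
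\]
Hence
\[
\|w^{k+L}-w^k\|_{L^1}=\|w^{k+L}-w^k\|_{L^2}^2\lesssim J(w^0)+L\big(J(w^k)-J(w^{k+L})\big).
\]
Split $N$ steps into $O(\sqrt N)$ blocks of length $L\le\sqrt N$. With \eqref{space} we get
\[
\int\chi_i^n(1-\chi_i^{n+N})\,dx\le\|w^N-w^0\|_{L^1}\lesssim\sqrt N J(w^0)\lesssim_\sigma\sqrt{Nh}\,E_0 .
\]
Summing over $i$ bounds $\|\chi^{n+N}-\chi^n\|_{L^1}$. Together with \eqref{space}, this gives the convergence of $\chi^h(t)$ for all $t$ along a subsequence, and the H\"older continuity of the limit.

Next let $v_i^n=\sigma(i,u^n)$. By \eqref{metric},
\[
\frac1{2c_*\eps}\int G(z)\,|v_i^n(x+\eps z)-v_i^n(x-\eps z)|\,dz\le e^n(x).
\]
By lower semicontinuity, $|\nabla\sigma(i,u(t))|\le\mu_t$ for each $i$. So $\chi(t)\in BV$. Since $\sigma(i,u(t))$ jumps by $\sigma_{ij}$ across $\Sigma_{ij}$, we get $\mu_t\ge\mu_{\chi(t)}$. As $\mu_0(\T)\le E(\chi^0)$, it follows that $\mu_0=\mu_{\chi^0}$.

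\step{Step 2: Proof of (i) and (ii).}
By Proposition~\ref{Pdecay} we may assume that $\xi^h(t)\,dx\rightharpoonup0$ for a.e.\ $t$. For $t\ge h$ let $Q_h(t)=\int(D^h(t-h)+D^h(t))\,dx$. Then $\int Q_h\,dt\le2E_0$.

By Fatou's lemma, for a.e.\ $t$ there is a subsequence along which $Q_h(t)$ is bounded. Proposition~\ref{Pslice} gives the rectifiability of $\mu_t$ and (ii). It also shows that the varifolds of $\mu_t^h$ converge to that of $\mu_t$ along every such subsequence. Since $|\{Q_h>K\}|\le2E_0/K$, their integrals against a continuous test function converge in measure on $(0,T)$. These integrals are bounded, so they converge in $L^1(0,T)$. Thus \eqref{main2} becomes \eqref{dual} in the limit.

\step{Step 3: The phases have finite perimeter in space-time.}
Extend $\mu_t$ periodically to $\R^d$, and let $Z$ be the support of $d\mu_t\,dt$. By Huisken's monotonicity formula for Brakke flows \cite{Hu,Il95}, the quantity
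\[
(4\pi(t-s))^{-\frac{d-1}2}\int\exp\Big(-\frac{|y-x|^2}{4(t-s)}\Big)d\mu_s(y)
\]
is nonincreasing in $s<t$. It is therefore at least $\smin$ whenever $\mu_t$ has a tangent plane of density at least $\smin$ at $x$. By (ii) such points are dense in $Z$, so the bound holds for all $(x,t)\in Z$. In particular,
\[
\int\rho\Big(\frac{y-x}r\Big)d\mu_{t-r^2}(y)\gtrsim\smin r^{d-1}\qquad\text{for }(x,t)\in Z,\quad r<\min\{t,\tfrac12\}.
\]
Apply \eqref{brakke} with the test function $\rho((\cdot-x)/r)$ between the times $s$ and $t-r^2$, and average over $s\in(t-r,t-r/2)$. Since $|\nabla\rho|\le\rho$, this gives
\begin{equation}\label{lower}
\smin r^d\lesssim\int_{t-r}^t\int\rho\Big(\frac{y-x}r\Big)(1+|H|)\,d\mu_s\,ds .
\end{equation}

By Step 1, $\chi_i$ is locally constant off $Z$. Mollify it in space-time with a kernel supported in a ball of radius $r$. The gradient of the result is $O(1/r)$ and vanishes at distance more than $r$ from $Z$. By \eqref{lower}, for $t>2r$ this gradient is bounded by a multiple of the convolution of $(1+|H|)\,d\mu_t\,dt$ with $r^{-d-1}\rho(x/r)\mathbf 1_{\{|t|\le2r\}}$. Letting $r\to0$, we obtain
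\[
|\nabla_{x,t}\chi_i|\lesssim_\sigma(1+|H|)\,d\mu_t\,dt\qquad\text{on }\{t>0\}.
\]

\step{Step 4: The velocity.}
We follow \cite{MR,ST}. By \eqref{brakke}, the vector measure $j=(H,1)\,d\mu_t\,dt$ has nonpositive space-time divergence. This divergence is thus a Radon measure.

Blow up $j$ isotropically at a $|\nabla_{x,t}\chi_i|$-typical point, with the normalization $r^{-d}$. By Step 3 and the differentiation theorem for measures, the limit is a positive multiple of $(H,1)\,\mathcal H^d$ on the tangent plane of the space-time reduced boundary. At such a point the divergence has mass $O(r^d)$ in balls of radius $r$, so the limit is divergence-free. Therefore $(H,1)$ is tangent to the plane. This means that $\partial_t\chi_i+H\cdot\nabla\chi_i=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lsub}]
Continuity follows from the continuity of translations in $L^1$. Let $x_k=x+\eps(z_1+\dots+z_k)$. Apply \eqref{metric} along the chain $u^{n+1}(x_0),u^n(x_1),u^{n+1}(x_2),\dots,u^n(x_N)$:
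\[
f(x,z_1+\dots+z_N)\le\sum_{k\text{ odd}}f(x_{k-1},z_k)+\sum_{k\text{ even}}f(x_k,-z_k).
\]
Integrate against $\omega$, and add the same inequality for $-z_1,\dots,-z_N$. This is \eqref{sub}.

For $|z|\le1$, write $z=z_1+z_2+(z-z_1-z_2)$ and average over $z_1,z_2\in B_1$. This gives $F(z)\lesssim\int_{B_3}F\lesssim m$. A general $z$ is cut into an odd number $N\le|z|+2$ of equal pieces of length at most one. For \eqref{moment}, take $\omega=\zeta+\eps\|\nabla\zeta\|_\infty$ and $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lbal}]
The function $e^n$ is Lipschitz, and $\nabla\min_j\phi_j^n=\nabla\phi_i^n$ a.e.\ on $\{u^{n+1}=i\}$. Since $\nabla G=-zG$,
\begin{equation}\label{EL}
\int z\,Gf^n\,dz=\eps\nabla e^n\qquad\text{a.e.}
\end{equation}
By the definition of $D^n$ and the symmetry of $\sigma$ and $G$,
\[
\int\zeta\,(e^{n+1}+hD^n)\,dy=\iint\zeta(x+\eps z)\,Gf^n\,dz\,dx .
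\]
The choice $\zeta=1$ gives \eqref{apriori}. For general $\zeta$, expand to second order and use \eqref{EL}, \eqref{moment} and $\eps^2=2h$. This gives \eqref{balance}.

The map $\Phi(y)=y+\eps^2B(y)$ is a diffeomorphism of $\T$. By minimality,
\[
e^{n+1}(\Phi(y))\le\frac1{c_*\eps}\phi^{n+1}_{u^n(y)}(\Phi(y))=\int G(z+\eps B(y))\,f^n(y-\eps z,z)\,dz .
\]
With $\tilde\zeta=(\zeta\circ\Phi)\det\nabla\Phi$ we deduce
\[
\int\zeta e^{n+1}dx\le\iint\tilde\zeta(x+\eps z)\,G\big(z+\eps B(x+\eps z)\big)f^n(x,z)\,dz\,dx .
\]
We expand both factors, with all functions on the right evaluated at $x$:
\begin{align*}
\tilde\zeta(x+\eps z)&=\zeta+\eps z\cdot\nabla\zeta+\eps^2\big(\tfrac12z\cdot\nabla^2\zeta\,z+\nabla\cdot(\zeta B)\big)+\dots,\\
\frac{G(z+\eps B(x+\eps z))}{G(z)}&=1-\eps z\cdot B+\eps^2\big(\tfrac12(z\cdot B)^2-\tfrac12|B|^2-z\cdot\nabla B\,z\big)+\dots
\end{align*}
Since $\|\nabla B\|_\infty^2\lesssim\|B\|_\infty\|\nabla^2B\|_\infty$, the remainder in the product is at most
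\[
\eps^3\exp(2|z|)\Big(C_d\|\nabla^2B\|_\infty\,\zeta(x)+C\big(1+\|\nabla B\|_\infty+\eps\|\nabla^2B\|_\infty\big)\Big).
\]
By \eqref{moment}, it contributes $h$ times the error terms in \eqref{diss}. By \eqref{EL}, the first-order term contributes $\eps^2\int(\nabla\cdot(\zeta B)-\Delta\zeta)\,e^n dx$. Adding the second-order terms, we obtain up to these errors
\[
\int\zeta\,\frac{e^{n+1}-e^n}h\,dx\le\int S^n:\nabla(2\zeta B-\nabla\zeta)+\zeta B\cdot M^nB\,dx .
\]
Subtracting \eqref{balance} gives \eqref{diss}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LM}]
Differentiate the identity $c_*\eps\nabla e^n=\sum_i\chi_i^{n+1}\nabla\phi_i^n$. Since $\nabla^2G=(z\otimes z-\Id)G$, the absolutely continuous part of $\eps^2\nabla^2e^n$ is $M^n$. On $\Sigma^{n+1}_{ij}$, with $\nu$ pointing into Phase $i$, we have $\nabla(\phi_i^n-\phi_j^n)=-|\nabla(\phi_i^n-\phi_j^n)|\,\nu$. So the jump part is $-\nu\otimes\nu\,\mu^n$.
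\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prig}]
Fix $z'\perp\nu$, and put $g(s)=g_{z'}(s)=F(s\nu+z')+F(s\nu-z')$ for $s>0$. Let $s=s_1+\dots+s_N$ with $N$ odd and $s_k>0$. Applying \eqref{sub} to $z_k=s_k\nu\pm(-1)^kz'$, we get
\begin{equation}\label{gsub}
\hat g(s):=\exp(-\kappa(s+|z'|))\,g(s)\le\sum_kg(s_k).
\end{equation}

\step{Step 1: Cutting a segment into uniformly distributed pieces.}
We claim that
\begin{equation}\label{cut}
\frac{\hat g(s)}s\le\frac2{a^2}\int_0^ag\,dt\qquad\text{whenever }s\ge\tfrac32a .
\end{equation}
Let $U$ be uniformly distributed on $(0,1)$, and let $U'=U+\frac12\bmod1$. Then $U'$ and $\frac32-U-U'$ are uniform as well. We may add to these three variables any number of pairs $U,1-U$. So for each odd $N\ge3$ and each interval, there are $N$ uniform variables on that interval with constant sum.

Take the largest odd $N\ge3$ with $s/N\ge a/2$. Then $s/N<\frac56a$, so $a':=2s/N-a$ lies in $[0,\frac23a)$. The $N$ variables on $(a',a)$ have sum $s$. Taking the expectation in \eqref{gsub} gives
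\[
\frac{a^2-a'^2}2\,\frac{\hat g(s)}s\le\int_{a'}^ag\,dt .
\]
Repeat with $a'$ in place of $a$, and sum. This proves \eqref{cut}.

\step{Step 2: The Gaussian weight.}
Let $p(s)=(2-s^2)\exp(-s^2/2)$ and $q=p+\eta\tilde p$, where $\tilde p$ is admissible and $|\eta|$ is small. We have $p'=-s(4-s^2)\exp(-s^2/2)$ and $\tilde p'(0)=0$. Hence $q$ decreases on $[0,\frac32]$, vanishes at some $a_0$ close to $\sqrt2$, and is negative on $(a_0,\infty)$. Define
\[
W(a)=-\int_0^a\frac{t^2}2q'\,dt\quad(a\le a_0),\qquad\tilde W(s)=-\int_{a_0}^stq\,dt\quad(s\ge a_0).
\]
The positive measures $dW$ and $d\tilde W$ have the same mass, because $\int_0^\infty tq\,dt=0$. Moreover
\begin{equation}\label{split}
\int_0^\infty qg\,ds=\int_0^{a_0}\Big(\frac2{a^2}\int_0^ag\Big)dW(a)-\int_{a_0}^\infty\frac{g(s)}s\,d\tilde W(s).
\end{equation}
For $\eta=0$ we have $W(a)=\frac12a^4\exp(-a^2/2)$ and $\tilde W(s)=2\exp(-1)-s^2\exp(-s^2/2)$. Thus
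\[
\tilde W(\tfrac32)<0.01<0.25<W(\tfrac23a_0),\qquad\tilde W(\tfrac32a_0)<0.27<0.30<W(1).
\]
These inequalities persist for small $|\eta|$. By monotonicity they imply $\tilde W(s)\le W(\frac23s)$ for $a_0\le s\le\frac32a_0$. So the monotone coupling of $dW$ and $d\tilde W$ is concentrated on $\{s\ge\frac32a\}$. By \eqref{cut}, \eqref{split} and the growth bound for $F$,
\begin{equation}\label{qg}
\int_0^\infty qg\,ds\ge-\kappa\int_0^\infty(s+|z'|)\,|q|\,g\,ds\ge-C_d\,\kappa m\exp(2|z'|).
\end{equation}
Set
\[
K(z'):=\int_0^\infty pg_{z'}\,ds+(C_d+1)\kappa m\exp(2|z'|).
\]
Using \eqref{qg} with $\eta=0$ and with both signs of $\eta$, we get
\begin{equation}\label{K}
\kappa m\exp(2|z'|)\le K(z')\lesssim m\exp(2|z'|),\qquad\Big|\int_0^\infty\tilde pg_{z'}\,ds\Big|\lesssim_{\tilde p}K(z').
\end{equation}
Let $G'$ be the standard Gaussian on $\nu^\perp$. We have $\int\omega\,\nu\cdot S\nu\,dx=\int(2-s^2)GF\,dz$. Hence $\int G'K\,dz'=\sqrt{2\pi}\,\tau$ for a suitable $C_0(d)$. This proves $\kappa m\lesssim\tau\lesssim m$ and \eqref{linear}.

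\step{Step 3: Dependence on $z'$.}
Let
\[
\Gamma(z')=\int_0^\infty\exp(-s^2/2)\,g_{z'}(s)\,ds,\qquad\Gamma^*(z')=3\int_0^\infty\exp(-s^2/2)\,g_{z'}(s/3)\,ds .
\]
The function $\exp(-s^2/2)-9\exp(-9s^2/2)$ is admissible, so $|\Gamma-\Gamma^*|\lesssim K$. For $w'\perp\nu$, apply \eqref{sub} to
\[
s\nu\pm z'=(\tfrac s3\nu+w')+(\tfrac s3\nu-w')+(\tfrac s3\nu\pm z').
\]
This gives
\[
\Gamma(z')\le\tfrac23\Gamma^*(w')+\tfrac13\Gamma^*(z')+C_d\,\kappa m\big(\exp(2|z'|)+\exp(2|w'|)\big).
\]
By \eqref{K} and symmetry, $|\Gamma(z')-\Gamma(w')|\lesssim K(z')+K(w')$. Finally,
\[
\int\omega\xi\,dx=\int\omega\,\nu\cdot S\nu\,dx+\frac1{\sqrt{2\pi}}\int(d-1-|z'|^2)\,G'\,\Gamma\,dz' .
\]
The first term is $O(\tau)$. Since $(d-1-|z'|^2)G'$ has mean zero, the second is $O(\int(1+|z'|^2)G'K\,dz')$. H\"older's inequality and the upper bound for $K$ in \eqref{K} now give \eqref{discr}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lconc}]
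Suppose that $e^n(y)\le\lambda\smin/\eps$, and let $i=u^{n+1}(y)$. Then $G_h*(1-\chi_i^n)(y)\le c_*\lambda$. By Cauchy--Schwarz, $G_h*(1-\chi_i^n)\lesssim\sqrt\lambda$ on $B_{2\eps}(y)$. If $\lambda$ is small, \eqref{major} shows that $u^{n+1}$ is constant on this ball.

Hence $e^n\gtrsim\smin/\eps$ on $B_\eps(x)$ if $u^{n+1}$ is not constant there. The same holds for $e^{n-1}$ and $u^n$. If $u^n$ and $u^{n+1}$ are different constants on $B_\eps(x)$, the bound for $e^n$ follows from its definition.

For the second claim, note that $f^n(y,z)=0$ if $\eps|z|<\dist(y,I)$. So only pairs with $|x-y|\ge R\ell$ or $|z|\ge R$ contribute to
\[
e_\ell^n(x)=\iint\rho_\ell(x-y)\,G(z)f^n(y,z)\,dz\,dy .
\]
In the first case, $\rho_\ell(x-y)\lesssim\exp(-R/2)\rho_{2\ell}(x-y)$. In the second case we use the growth bound of Lemma~\ref{Lsub}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lconv}]
We may assume that $|A|>0$. Choose a continuous, compactly supported $b\colon\R^k\to[0,1]$ with $b=1$ on $A$ and $|\spt b|\le2|A|$. Define $R$ by $|B_R|=3|A|$. Let $\Omega$ be an open ball around $0$ which contains the closed $R$-neighborhood of $\spt b$. Let $\mathcal K\subset C(\overline\Omega)$ be the compact convex set of convex $R$-Lipschitz functions which vanish at $0$.

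For $\Psi\in\mathcal K$, the map $y\mapsto y+\nabla\Psi(y)$ does not decrease distances. Hence $\int_\Omega b(y+\nabla\Psi)\,dy\le2|A|$. So there is a constant $c_\Psi>0$ such that
\[
b_\Psi(y):=b(y+\nabla\Psi(y))+c_\Psi
\]
has mass $|B_R|$ on $\Omega$. By Brenier's theorem \cite{Bre}, there is exactly one $\Psi^+\in\mathcal K$ whose gradient pushes $b_\Psi\,dy$ forward to the Lebesgue measure on $B_R$. By \cite{Mc}, its Alexandrov Hessian satisfies $\det\nabla^2\Psi^+=b_\Psi$ a.e.\ in $\Omega$.

Uniform convergence in $\mathcal K$ implies a.e.\ convergence of the gradients. So $b_\Psi$ depends continuously on $\Psi$ in $L^1$, and by uniqueness $\Psi\mapsto\Psi^+$ is continuous. Schauder's theorem provides a fixed point $\Psi$, and
\begin{equation}\label{MA}
\det\nabla^2\Psi(y)\ge b(y+\nabla\Psi(y))\qquad\text{for a.e.\ }y\in\Omega .
\end{equation}

Extend $\Psi$ to a convex $R$-Lipschitz function on $\R^k$, and let
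\[
\psi(x)=\min_y\big\{\Psi(y)+\tfrac12|x-y|^2\big\}.
\]
Then $0\le\nabla^2\psi\le\Id$. The minimizer $y(x)$ satisfies $\nabla\psi(x)=x-y(x)\in\partial\Psi(y(x))$. In particular $|\nabla\psi|\le R$, and $y(A)\subset\Omega$.

Where $\det\nabla y=0$, the matrix $\nabla^2\psi=\Id-\nabla y$ has the eigenvalue $1$. By the area formula, for a.e.\ other $x\in A$ the function $\Psi$ is twice differentiable at $y(x)$ and \eqref{MA} holds there. Then $\det\nabla^2\Psi(y(x))\ge b(x)=1$, so $\nabla^2\Psi(y(x))$ has an eigenvalue $\ge1$. Therefore $\nabla^2\psi=\Id-(\Id+\nabla^2\Psi)^{-1}$ has an eigenvalue $\ge\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pdecay}]
In this proof, constants may depend on $\Lambda$. The step $n=0$ contributes $O(hE_0)$, so let $n\ge1$. Put $R=2\log(1/\kappa)$ and $a=R\kappa$. Let $A$ be the set of $x\in[0,\Lambda]^d$ with $\dist(x,I)\le2R\ell$.

By Lemma~\ref{Lconc}, a maximal $2\eps$-separated subset of $I\subset\T$ has $O(\eps^{1-d}E_0/\smin)$ points. Hence
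\[
|A|\lesssim(R\ell)^d\eps^{1-d}E_0/\smin\lesssim(R/\kappa)^d\,\delta=a^d .
\]
Let $\psi$ be given by Lemma~\ref{Lconv}, and let $\eta\in C_c^\infty(\R^d;[0,1])$ equal $1$ on $[0,\Lambda]^d$. The periodization $X$ of $\rho_\ell*(\eta\nabla\psi)$ satisfies
\[
|X|\lesssim a,\qquad|\nabla X|\lesssim1,\qquad|\nabla^2X|\lesssim1/\ell .
\]
We apply \eqref{diss} with $\zeta=1$ and $B=-X/a$. Since $\eps\lesssim\eps/\ell=\kappa\le a$, this gives
\[
\int_\T S^n:\nabla X\,dx\lesssim a\Big(E_0+\int D^ndx\Big).
\]
On the other hand, $S_\ell^n:\nabla^2\psi\ge\lambda_1\Delta\psi$ by convexity. With the first inequality in \eqref{pointwise},
\[
\int_\T S^n:\nabla X\,dx=\int_{\R^d}S^n_\ell:\nabla(\eta\nabla\psi)\,dx\ge\frac12\int_A(\lambda_1+C_0\kappa e^n_\ell)\,dx-CaE_0 .
\]
Off $A$ we have $|\lambda_1|\lesssim e^n_\ell\lesssim\kappa e^n_{2\ell}$, by Lemmas~\ref{Lsub} and~\ref{Lconc}. Altogether,
\[
\int_\T(\lambda_1+C_0\kappa e_\ell^n)\,dx\lesssim a\Big(E_0+\int D^ndx\Big).
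\]
Multiply by $h$ and sum over $n$, using \eqref{apriori}. The second inequality in \eqref{pointwise} and H\"older's inequality give
\[
\int_0^T\!\!\int|\xi_\ell^h|\,dx\,dt\lesssim_{\beta,T}a^\beta E_0 .
\]
It remains to choose $\beta\in(2d\gamma,1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pslice}]
We use two theorems of Allard.
\begin{enumerate}
\item[(A1)] A $(d-1)$-varifold with bounded first variation, whose weight has positive upper $(d-1)$-density almost everywhere, is rectifiable \cite[5.5]{Al72}.
\item[(A2)] Let $m_k\ge0$ be bounded in $L^1(B')$, where $B'$ is an open ball. Suppose that $\int m_k\nabla\cdot Y\to0$ uniformly over all $Y\in C_c^\infty(B')$ with $|\nabla Y|\le1$. Then a subsequence converges in $L^1_{\rm loc}(B')$ to a constant \cite[1.(4)]{Al86}.
\end{enumerate}

\step{Step 1: First variation.}
Pass to a subsequence such that $D^n dx\rightharpoonup\mathcal D$ and the varifolds of $\mu^n$ converge to some $V$. By \eqref{Mid} and $\xi^n\rightharpoonup0$, the weight of $V$ is $\mu$, and $\int S^n:\nabla B\,dx$ converges to the first variation of $V$. By \eqref{diss}, this first variation is bounded. By \eqref{balance}, also $e^{n-1}dx\rightharpoonup\mu$.

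Let $X_h$ be smooth fields supported in a ball $B_r$. Suppose that $|X_h|\le a$, that $\nabla X_h$ is bounded, and that $\eps|\nabla^2X_h|\le\kappa$. Use \eqref{diss} with a cutoff $\zeta$ for $B_r$ in $B_{2r}$ and with $B=\pm\lambda X_h$. Let $h\to0$, and then optimize in $\lambda>0$. This gives
\begin{equation}\label{FV}
\limsup_{h\to0}\Big|\int S^n:\nabla X_h\,dx\Big|\lesssim a\sqrt{\mu(B_{2r})\,\mathcal D(B_{2r})}+\kappa\,\mu(B_{2r}).
\end{equation}

\step{Step 2: Rectifiability.}
Let $\kappa$ be a small constant and $\ell=\eps/\kappa$. We first claim that $\lambda_2\ge c_1e_\ell$ for some $c_1=c_1(d)>0$. By \eqref{Mid}, $M_\ell\ge-C\kappa^2e_\ell\,\Id$. If $\lambda_2<c_1e_\ell$, then two eigenvalues of $M_\ell$ exceed $(1-c_1)e_\ell$, and so $|\xi_\ell|\ge e_\ell/2$. For small $c_1$ and $\kappa$ this contradicts \eqref{pointwise}.

The lowest unit eigenvector of $S_\ell(x)$ has a coordinate of modulus at least $d^{-1/2}$. On the corresponding coordinate hyperplane we therefore have $S_\ell(x)\ge(c_1/d-C\kappa)\,e_\ell(x)\,\Id$.

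For $\mu$-a.e.\ $x_0$ there are arbitrarily small $r$ such that the balls around $x_0$ satisfy
\[
\mu(B_{4r})\lesssim m:=\mu(B_r),\qquad\mathcal D(B_{4r})\le C(x_0)\,m .
\]
Let $R$ be a large constant, and let $A$ be the closed $2R\ell$-neighborhood of $I\cap B_{2r}$. Denote by $\pi_1,\dots,\pi_d$ the projections onto the coordinate hyperplanes. Counting separated points with Lemma~\ref{Lconc}, we find for small $h$
\[
|\pi_kA|^{\frac1{d-1}}\lesssim a:=\frac R\kappa\Big(\frac m{\smin}\Big)^{\frac1{d-1}}.
\]
Let $\psi_k$ be given by Lemma~\ref{Lconv} for $\pi_kA$, and put $\psi=\sum_k\psi_k\circ\pi_k$. Then
\[
S_\ell:\nabla^2\psi\ge\Big(\frac{c_1}{2d}\mathbf 1_A-C\kappa\Big)e_\ell\qquad\text{a.e.}
\]
Apply \eqref{FV} to $X_h=\eta\,\rho_\ell*\nabla\psi$, where $\eta$ is a cutoff for $B_r$ in $B_{2r}$. Note that $(\eta S)_\ell-\eta S_\ell\to0$ in $L^1$. Also $\limsup\int_{B_r\setminus A}e_\ell\,dx\lesssim\exp(-R/2)\,m$ by Lemma~\ref{Lconc}. We obtain
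\[
m\lesssim\Big(\kappa+\exp(-R/2)+\frac ar+C(x_0)\,a\Big)m .
\]
Fix $\kappa$ small and $R$ large, depending only on $d$. For small $r$ it follows that $a\gtrsim r$, that is, $m\gtrsim\smin r^{d-1}$. By (A1), $V$ is rectifiable. It is thus determined by $\mu$, and the whole sequence of varifolds converges.

\step{Step 3: Blow-up.}
At $\mu$-a.e.\ $x_0$, the varifold $V$ has a tangent plane $\nu^\perp$ of density $\theta\in(0,\infty)$, and $\mathcal D(B_r(x_0))=O(r^{d-1})$. Magnify by the factor $1/r$ around such a point. The result solves Algorithm~\ref{algo} on a larger torus, with $\eps/r$ in place of $\eps$. The energy measure is multiplied by $r^{1-d}$ and the dissipation measure by $r^{3-d}$.

Choose a diagonal sequence $r\to0$, with $h\to0$ so fast that in the new variables $\eps(1+E_0)\to0$ and
\[
e\,dx\rightharpoonup\theta\,\Hd\llcorner\nu^\perp,\qquad D\to0\text{ in }L^1_{\rm loc},\qquad\int_{\R^d}\rho\,e\,dx\le C,\qquad\int_{\R^d}\rho\,\nu\cdot S\nu\,dx\to0 .
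\]
The constants in Lemmas~\ref{Lbal} and~\ref{Lsub} and in Proposition~\ref{Prig} do not depend on $\Lambda$. In particular, \eqref{FV} holds for this sequence, with $\mathcal D=0$.

Let $F$ belong to the weight $\rho$. Then $\tau\to0$. For $\lambda\in(0,1)$, apply \eqref{linear} to
\[
\tilde p(s)=\exp(-s^2/(2\lambda^2))-\lambda^2\exp(-s^2/2).
\]
We see that the mean of $F$ over $\{|s|<\lambda,\ |z'|<L\}$ is at most $C_L\lambda+o(1)$. Averaging \eqref{sub} with $N=3$ turns this into a pointwise bound of the same form.

In particular $F(z')\to0$ for all $z'\perp\nu$, including $z'=0$. Since
\[
F(z+w)\le(1+o(1))\big(F(z)+F(w)+F(0)\big),
\]
a subsequence of the $F$ converges locally uniformly to a continuous function of $z\cdot\nu$. By \eqref{linear}, this limit is a multiple of $|z\cdot\nu|$.

Now let $v(x,z)=\eps^{-1}\sigma(u^n(x),u^n(x+\eps z))$. Then $|v(x,z)-c_*f(x,z)|\le c_*f(x,0)$, which tends to zero in $L^1(\rho\,dx)$. Also $v(x,-z)=v(x-\eps z,z)$. Hence $\int\rho\,v(x,z)\,dx$ converges to a multiple of $|z\cdot\nu|$. For $z'\perp\nu$ and $s,s'>0$, the functions
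\begin{equation}\label{defects}
v(x,z')\qquad\text{and}\qquad v(x,s\nu)+v(x+\eps s\nu,s'\nu)-v(x,(s+s')\nu)
\end{equation}
are nonnegative. So both tend to zero in $L^1_{\rm loc}$.

\step{Step 4: The energy of the columns.}
For $x'\in\nu^\perp$ and $s>0$ let
\[
m(x',s):=\int_{-1}^{1-\eps s}v(x'+y\nu,s\nu)\,dy,\qquad m_h:=m(\cdot,1).
\]
From now on, limits of functions of $x'$ are taken in $L^1_{\rm loc}(\nu^\perp)$. By \eqref{moment}, contributions from heights $y$ bounded away from $0$ are negligible.

By \eqref{defects}, $m(\cdot,s)$ is asymptotically additive in $s$. Hence $m(\cdot,s)-s\,m_h\to0$ for rational $s$. This extends to all $s>0$, because the local $L^1$-norm of $m(\cdot,s)$ is $O(s)+o(1)$. Using also the first function in \eqref{defects}, we get for all $z$ and all $z'\perp\nu$
\[
c_*\int_{-1}^1f(\cdot+y\nu,z)\,dy-|z\cdot\nu|\,m_h\to0,\qquad m_h(\cdot+\eps z')-m_h\to0 .
\]
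By \eqref{moment} we may integrate these relations in $z$ and $z'$. The first one gives
\[
\int_{-1}^1e\,dy-m_h\to0,\qquad\int_{-1}^1S\,dy-m_h(\Id-\nu\otimes\nu)\to0 .
\]
In particular $m_h\rightharpoonup\theta$. The second one gives $m_h-\varphi_{K\eps}*m_h\to0$ for each fixed $K$, where $\varphi_{K\eps}$ is a standard mollifier on $\nu^\perp$ of radius $K\eps$.

Let $Y_h$ be smooth vector fields on $\nu^\perp$, supported in its unit ball $B'$, with $|\nabla Y_h|\le1$. Let $\eta\in C_c^\infty(-1,1)$ equal $1$ near $0$. Applying \eqref{FV} to $X_h=\eta(y)(\varphi_{K\eps}*Y_h)(x')$ yields
\[
\limsup\Big|\int m_h\nabla\cdot Y_h\,dx'\Big|\lesssim\frac\theta K .
\]
Since $K$ is arbitrary, (A2) shows that $m_h\to\theta$ in $L^1_{\rm loc}(B')$.

\step{Step 5: Quantization.}
Let $\mathcal S$ be the closed set consisting of $0$ and all finite sums of surface tensions. Consider the points $x'+y\nu$ with $y\in\eps(b+\mathbb Z)\cap(-1,1)$. Let $N(x',b)\in\mathcal S$ be the sum of the tensions between the values of $u^n$ at consecutive points. This function is $1$-periodic in $b$, and $\int_0^1N\,db=m_h$.

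For $s\in(0,1)$, define $N_s(x',b)$ in the same way from the union of the grids for $b$ and $b+s$. By \eqref{metric}, $N_s(x',b)$ dominates both $N(x',b)$ and $N(x',b+s)$. Moreover $\int_0^1N_s\,db=m(\cdot,s)+m(\cdot,1-s)$. Therefore
\begin{align*}
\dist(m_h,\mathcal S)&\le\int_0^1\!\!\int_0^1|N(\cdot,b)-N(\cdot,b+s)|\,db\,ds\\
&\le2\int_0^1\big(m(\cdot,s)+m(\cdot,1-s)-m_h\big)\,ds\to0 .
\end{align*}
Together with Step 4, this gives $\theta\in\mathcal S$.
\end{proof}

\end{document}
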